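# RIGIDITY IN COVERING SPACES OF ARITHMETIC HYPERBOLIC ORBIFOLDS

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

Lackenby, Long and Reid [27] proved that an arithmetic Kleinian group is large once one of its congruence subgroups has positive first Betti number. They thereby obtained, without a totally geodesic surface, a conclusion that is easy when there is one. Agol [2] has since shown that all closed hyperbolic 3-manifold groups are large.

A closed totally geodesic hypersurface gives more than largeness. Bending along it deforms the conformal and projective structures of a finite cover [22]. In the arithmetic case it also gives a *congruence* subgroup with a non-abelian free quotient [28]. We show that, unlike largeness in dimension three, both conclusions can fail for rank one arithmetic lattices without such a hypersurface.

Deformations of closed hyperbolic 3-manifolds were studied by Kapovich [23], Scannell [31], and Cooper, Long and Thistlethwaite [16]. Their work gives individual rigid and flexible manifolds, and raises the question of whether every closed hyperbolic 3-manifold has a flexible finite cover. Largeness does give deformations into the centralizer of a representation (compare [5]), so we allow for these.

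**Definition.** A lattice $\Delta$ in a connected semisimple Lie group $L$ is *rigid up to centralizers* if the following holds for every Lie group $H$ and every continuous homomorphism $\iota:L\to H$. Each homomorphism $\Delta\to H$ sufficiently close to $\iota|_\Delta$ is conjugate to $\gamma\mapsto z(\gamma)\iota(\gamma)$, for some homomorphism $z$ from $\Delta$ to the centralizer of $\iota(L)$.

Our first theorem covers all finite index subgroups, congruence or not.

**Theorem 1.1.** *Let $\Gamma<\mathrm{SL}(2,\mathbb C)$ be a cocompact arithmetic lattice with invariant trace field $k$. The following are equivalent.*

*(i) $[k:k\cap\mathbb R]>2$.*

*(ii) $H^1(\Delta,V)=0$ for every finite index subgroup $\Delta<\Gamma$ and every non-trivial irreducible finite-dimensional representation $V$ of the real Lie group $\mathrm{SL}(2,\mathbb C)$.*

*(iii) Every finite index subgroup of $\Gamma$ is rigid up to centralizers.*

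This answers the question above negatively.

**Corollary 1.2.** *Let $M$ be a closed orientable arithmetic hyperbolic 3-manifold with $[k:k\cap\mathbb R]>2$, such as the Weeks manifold. The holonomy of every finite cover of $M$ is locally rigid in $\mathrm{SO}(4,1)$, $\mathrm{SL}(4,\mathbb R)$, $\mathrm{SU}(3,1)$ and $\mathrm{SO}(3,2)$. In particular, the standard conformal and projective structures of these covers cannot be deformed.*

The same phenomenon occurs in dimension seven.

**Theorem 1.3.** *Every trialitarian arithmetic lattice in $\mathrm{Spin}(7,1)$ is rigid up to centralizers.*

We next consider free quotients. Arithmetic lattices of the first type in $\mathrm{PU}(n,1)$ (see §5) have congruence subgroups with positive first Betti number [24], so they satisfy the hypothesis used in [27]. Some complex hyperbolic lattices with $n\le3$ are known to be large [18]. Put
$$\Lambda_n=\tfrac{25}{32}\left(2n-\tfrac{25}{32}\right).$$

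**Theorem 1.4.** *Let $\Gamma<\mathrm{PU}(n,1)$ be a cocompact congruence lattice of the first type, and let $\Delta<\Gamma$ have index less than $\Lambda_n/16$. Then any two linearly independent classes in $H^1(\Delta,\mathbb C)$ have non-zero cup product. In particular, if $n\ge11$, no congruence subgroup of $\Gamma$ maps onto a non-abelian free group.*

The closest earlier results that we know are those of Clozel [15], on non-vanishing of cup products after Hecke translation, and of Koziarz and Mok [25], who exclude holomorphic submersions onto ball quotients of lower dimension.

In [27], largeness comes from linear growth of mod $p$ homology in cyclic covers of an orbifold. For congruence orbifolds of high complex dimension, that criterion never applies.

**Theorem 1.5.** *Let $\Gamma$ be as in Theorem 1.4, with $n\ge42$. Then $[\Gamma,\Gamma]$ is finitely generated. Hence $\dim H_1(\Delta,\mathbb F_p)$ is bounded as $p$ runs over all primes and $\Delta$ over all subgroups containing $[\Gamma,\Gamma]$.*

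**Theorem 1.6.** *Let $\Gamma$ be as in Theorem 1.4 and torsion-free, and let $Y$ be a closed manifold. Every homomorphism $\Gamma\to\pi_1(Y)$ has cyclic image if either*

*(i) $Y$ is real hyperbolic and $n\ge11$; or*

*(ii) $Y$ is complex hyperbolic of complex dimension $d$, and $\Lambda_n>4d(d+1)(d^2+d+4)$.*

The ingredients are classical, although we do not know these theorems from the literature. The Galois argument of §2.2 is the one behind purity of weights in cuspidal cohomology [19]; see also [6]. What matters here is that it needs no congruence hypothesis. The construction in §2.3 is that of [26] and [14]. Combining Hersch's method [20] with an automorphic spectral gap is familiar from gonality bounds [1]. The observation of §6 is that the Schwarz lemma makes the resulting upper bound independent of $n$.

These results fall short of the two main problems left by [27] and [2]. We do not decide whether every arithmetic Kleinian group has a congruence subgroup with positive first Betti number. Nor do we decide largeness in higher dimensions: in particular, the lattices of Theorem 1.4 could have non-congruence subgroups of high index with free quotients.

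## 2. Cohomology of arithmetic hyperbolic 3-orbifolds

**2.1** We refer to [29] for background. Let $\Gamma$ be as in Theorem 1.1. The field $k\subset\mathbb C$ has exactly one complex place. Thus, writing $c$ for complex conjugation, its only non-real embeddings are the inclusion and $c|_k$.

There is a quaternion division algebra $B$ over $k$, ramified at all real places, and a $k$-linear embedding $\rho:B\to M(2,\mathbb C)$, such that $\Gamma$ is commensurable with $\rho(\mathcal O^1)$. Here $\mathcal O$ is an order of $B$, and the superscript denotes elements of norm one.

The irreducible complex representations of the real Lie group $\mathrm{SL}(2,\mathbb C)$ are
$$V_{a,b}=\mathrm{Sym}^a\mathbb C^2\otimes\overline{\mathrm{Sym}^b\mathbb C^2},\qquad a,b\ge0.$$
Cohomology commutes with complexification, so these suffice for (ii).

**Theorem 2.1.** (Borel–Wallach [9]) *Let $\Delta<\mathrm{SL}(2,\mathbb C)$ be a cocompact lattice and $U$ a finite-dimensional unitary representation of $\Delta$. If $a\ne b$, then $H^*(\Delta,V_{a,b}\otimes U)=0$.*

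Indeed, by Chapter VII of [9], this cohomology is a sum of groups $H^*(\mathfrak g,K;\pi\otimes V_{a,b})$, where $\pi$ runs over the irreducible summands of the unitary representation induced from $U$. Each vanishes by [9, II.6.12], since the Cartan involution takes $V_{a,b}$ to the inequivalent representation $V_{b,a}$.

**2.2** Here we prove that (i) implies (ii).

**Lemma 2.2.** *If $[k:k\cap\mathbb R]>2$, there is a field automorphism $\sigma$ of $\mathbb C$, fixing $k$ pointwise, such that $\sigma c|_k$ is a real embedding.*

*Proof.* If $c(k)=k$, then $c|_k$ has order two and its fixed field $k\cap\mathbb R$ has index two. So $c(k)\ne k$. The two fields have equal degree, so $c(k)$ is not contained in $k$. Choose $\sigma\in\mathrm{Aut}(\mathbb C/k)$ moving an element of $c(k)$. Then $\sigma c|_k\ne c|_k$.

Composition with $\sigma$ permutes the embeddings of $k$ and fixes the inclusion. Hence $\sigma c|_k$ is not the inclusion either. All remaining embeddings are real. $\square$

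**Lemma 2.3.** *Let $V$ be a complex matrix representation of a group $\Delta$. Let $V^\sigma$ be obtained by applying a field automorphism $\sigma$ of $\mathbb C$ to its entries. Then $H^j(\Delta,V)$ and $H^j(\Delta,V^\sigma)$ have the same dimension.*

*Proof.* Applying $\sigma$ to the values of cochains is a semilinear isomorphism of cochain complexes. $\square$

**Proposition 2.4.** *Suppose that $[k:k\cap\mathbb R]>2$. If $\Delta$ is commensurable with $\Gamma$ and $(a,b)\ne(0,0)$, then $H^*(\Delta,V_{a,b})=0$.*

*Proof.* By Theorem 2.1 we may assume $a=b>0$. Restriction to a finite index subgroup is injective on cohomology with these coefficients, so we may also assume $\Delta<\rho(\mathcal O^1)$. Regard $\Delta$ as a subgroup of $B^1$. With $\sigma$ as in Lemma 2.2,
$$V_{a,a}^\sigma=\mathrm{Sym}^a(\sigma\rho)\otimes\mathrm{Sym}^a(\sigma c\rho).$$

The embedding $\sigma\rho$ is $k$-linear. By the Skolem–Noether theorem it is conjugate to $\rho$.

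The embedding $\sigma c\rho$ is linear with respect to the real embedding $\tau=\sigma c|_k$. It is therefore conjugate to
$$B\longrightarrow B\otimes_{k,\tau}\mathbb R\longrightarrow M(2,\mathbb C),$$
where the second map is the standard representation of Hamilton's quaternions. This takes $B^1$ into $\mathrm{SU}(2)$.

Thus $V_{a,a}^\sigma\cong V_{a,0}\otimes U$ with $U$ unitary. Since $a\neq0$, its cohomology vanishes by Theorem 2.1. Now apply Lemma 2.3. $\square$

**Remark.** Arithmeticity was used only to obtain $\sigma$. The proposition holds for any cocompact lattice whose invariant quaternion algebra is ramified at a real embedding of the form $\sigma c|_k$, with $\sigma\in\mathrm{Aut}(\mathbb C/k)$.

**2.3** The next proposition shows that (ii) implies (i).

**Proposition 2.5.** *If $[k:k\cap\mathbb R]=2$, then for each $a\ge1$ there is a finite index subgroup $\Delta<\Gamma$ with $H^1(\Delta,V_{a,a})\ne0$.*

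*Proof.* The field $k_0=k\cap\mathbb R$ is totally real. One of its real places, $w_0$, lies under the complex place of $k$, and the others split in $k$. Let $T$ be a non-empty finite set of finite places of $k$ containing those at which $B$ ramifies.

If $v\in T$ lies over $w$, then $[k_v:(k_0)_w]\le2$, whereas $(k_0)_w$ has at least three quadratic extensions. By weak approximation there is therefore a totally imaginary quadratic extension $K/k_0$ such that no place of $T$ splits in the quadratic extension $E=Kk$ of $k$.

There is a unitary Hecke character $\chi$ of $K$ with archimedean component $(z/|z|)^{a+1}$ above $w_0$ and $z/|z|$ at the other archimedean places. Indeed, this archimedean character kills the totally positive units of $k_0$, which have finite index in the units of $K$.

Put $\psi=(\chi\circ N_{E/K})\varepsilon$, where $\varepsilon$ is a finite order Hecke character of $E$. Finite order local characters can be prescribed at finitely many places. We may thus choose $\varepsilon$ so that $\psi_v$ is not invariant under $\mathrm{Gal}(E_v/k_v)$ for any $v\in T$.

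Automorphic induction [21, §12] gives a cuspidal representation of $\mathrm{GL}(2)$ over $k$. It is supercuspidal at $T$ and is a weight two discrete series at each real place. At the complex place it is the principal series $\pi_a$ with inducing characters $(z/|z|)^{\pm(a+1)}$.

By [21, §16] it transfers to $B^\times$, and the transfer is trivial on the norm one group at each real place. Restricting automorphic forms to the adelic points of $B^1$ shows that $\pi_a$ occurs in $L^2(\Delta\backslash\mathrm{SL}(2,\mathbb C))$ for some congruence subgroup $\Delta$ of $\rho(\mathcal O^1)$.

Finally, $H^1(\mathfrak{sl}(2,\mathbb C),\mathrm{SU}(2);\pi_a\otimes V_{a,a})\ne0$ (see [19, §3]). Matsushima's formula [9] gives $H^1(\Delta,V_{a,a})\ne0$. Replace $\Delta$ by $\Delta\cap\Gamma$. $\square$

## 3. Deformations

Our groups may have large first Betti number, so we need a relative form of Weil's rigidity criterion.

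**Proposition 3.1.** *Let $\Delta$ be a cocompact lattice in a connected semisimple Lie group $L$. Suppose that $H^1(\Delta,V)=0$ for every non-trivial irreducible finite-dimensional representation $V$ of $L$. Then $\Delta$ is rigid up to centralizers.*

*Proof.* Let $\iota:L\to H$ be given, and let $Z$ be the centralizer of its image. By complete reducibility, the Lie algebra of $H$ is $\mathfrak z\oplus\mathfrak m$, where $\mathfrak z$ is the Lie algebra of $Z$ and $\mathfrak m$ is a sum of non-trivial irreducible $L$-modules. Thus $H^1(\Delta,\mathfrak m)=0$.

Take a presentation $\langle s_1,\dots,s_g\mid r_1,\dots,r_l\rangle$ of $\Delta$. Evaluation on generators identifies the cocycles with a subspace of $\mathfrak m^g$, which by hypothesis is the space $B^1$ of coboundaries. Choose a complement $W$ to this subspace.

Every tuple in $H^g$ near $(\iota(s_i))$ can be written uniquely as
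$$\big(\exp(u_i)\,z_i\,\iota(s_i)\big),$$
with $u\in\mathfrak m^g$ near $0$ and $z\in Z^g$ near $1$.

At $(u,z)=(0,1)$, conjugation by $\exp(w)$, with $w\in\mathfrak m$, changes $u$ to first order by the coboundary of $w$. By the implicit function theorem, every sufficiently nearby tuple can therefore be conjugated, by an element near $1$, to one with $u\in W$.

Evaluate $r_j$ on such a tuple and write the result as $\exp(R_j(u,z))z'_j$, with $R_j\in\mathfrak m$ and $z'_j\in Z$. Since $Z$ commutes with $\iota(L)$, we have $R(0,z)=0$. Hence
$$R(u,z)=\Big(\int_0^1\partial_uR(tu,z)\,dt\Big)u .$$
The kernel of $\partial_uR(0,1)$ is the space of cocycles, so this linear map is injective on $W$. The same is true of the integral when $(u,z)$ is near $(0,1)$.

If the tuple defines a homomorphism, then $R(u,z)=0$, and so $u=0$. The relations then say that $s_i\mapsto z_i$ defines a homomorphism $\Delta\to Z$. $\square$

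*Proof of Theorem 1.1.* Propositions 2.4 and 2.5 show that (i) and (ii) are equivalent, and Proposition 3.1 shows that (ii) implies (iii).

Suppose that (ii) fails, and let $b:\Delta\to V$ be a cocycle that is not a coboundary. Take $H=V\rtimes\mathrm{SL}(2,\mathbb C)$. The homomorphisms $\gamma\mapsto(tb(\gamma),\gamma)$ tend to the inclusion as $t\to0$. For $t\ne0$ their affine actions on $V$ have no fixed point. But $\mathrm{SL}(2,\mathbb C)$ and its centralizer both fix the origin. So (iii) fails. $\square$

*Proof of Corollary 1.2.* As modules over $\mathrm{SO}(3,1)^\circ$, the Lie algebras $\mathfrak{so}(4,1)$ and $\mathfrak{so}(3,2)$ are $\mathfrak{so}(3,1)\oplus\mathbb R^{3,1}$. The Lie algebras $\mathfrak{sl}(4,\mathbb R)$ and $\mathfrak{su}(3,1)$ are $\mathfrak{so}(3,1)\oplus\mathrm{Sym}_0^2\mathbb R^{3,1}$.

In each case $\mathfrak z=0$. So $Z$ is discrete, and the elements $z_i$ in the proof of Proposition 3.1 are trivial. The statement about geometric structures follows from the Ehresmann–Thurston principle. $\square$

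**Examples.** Condition (i) holds whenever $k$ has odd degree, and so in infinitely many commensurability classes. These include the class of the Weeks manifold, whose field is cubic [29], and the quintic example in §6 of [27]. By [2], all these groups are large.

## 4. Trialitarian lattices

Let $F\subset\mathbb R$ be a totally real number field. Let $G$ be a simply connected $F$-group of type $D_4$, with $G(\mathbb R)=\mathrm{Spin}(7,1)$, that is compact at the other real places. It is *trialitarian* if the Galois action on its Dynkin diagram is transitive on the three outer vertices. The lattices in Theorem 1.3 are those commensurable with the integral points of such a group.

Write $\omega_1$ for the highest weight of the vector representation, and $\omega_3,\omega_4$ for those of the half-spin representations.

**Theorem 4.1.** (Raghunathan [30]) *Let $\Delta<\mathrm{Spin}(7,1)$ be a cocompact lattice, and let $V_\mu$ be the irreducible representation of highest weight $\mu$. Then $H^1(\Delta,V_\mu)=0$ unless $\mu$ is a multiple of $\omega_1$.*

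*Proof of Theorem 1.3.* Trialitarian lattices are cocompact. By Proposition 3.1 and Theorem 4.1, it suffices to show that $H^1(\Delta,V_{a\omega_1})=0$ for $a>0$. After passing to a finite index subgroup, we may assume $\Delta<G(F)$.

Choose $\sigma\in\mathrm{Aut}(\mathbb C/F)$ whose action on the diagram takes $\omega_1$ to $\omega_3$. As representations of $G(F)$, we have $V_{a\omega_1}^\sigma\cong V_{a\omega_3}$. Lemma 2.3 and Theorem 4.1 give the required vanishing. $\square$

For trivial coefficients and congruence subgroups, the vanishing of $H^1$ is a much deeper theorem of Bergeron and Clozel [4].

## 5. The first eigenvalue of a congruence ball quotient

Give $\mathbb H^n_{\mathbb C}$ holomorphic sectional curvature $-4$. Let $E$ be a totally imaginary quadratic extension of a totally real field $F$. Let $h$ be a Hermitian form on $E^{n+1}$ that has signature $(n,1)$ at one real place of $F$ and is definite at the others.

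A lattice in $\mathrm{PU}(n,1)$ is a *congruence lattice of the first type* if it contains the image of a principal congruence subgroup of such a group $\mathrm{SU}(h)$. We write $\lambda_1$ for the least positive eigenvalue of the Laplacian.

The following is a standard application of the method of Burger and Sarnak. We include the deduction to fix the constant.

**Proposition 5.1.** *If $X$ is a compact quotient of $\mathbb H^n_{\mathbb C}$ by a congruence lattice of the first type, then $\lambda_1(X)\ge\Lambda_n$.*

*Proof.* We may assume that the lattice is a principal congruence subgroup. Suppose that there is an eigenvalue $s(2n-s)$ with $0<s<25/32$. It gives a spherical automorphic representation, whose spherical function satisfies $\varphi_s(r)\asymp e^{-sr}$ at distance $r$.

Choose a plane in $E^{n+1}$ on which $h$ has signature $(1,1)$. Its special unitary group $J$ is the norm one group of a quaternion algebra over $F$. The symmetric space of $J$ is a complex line, of curvature $-4$.

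By [11, Theorem 1.1], the restriction of an automorphic representation to the real points of a semisimple rational subgroup is weakly contained in the automorphic representations of that subgroup. So the restriction of $\varphi_s$ to the complex line is an average of spherical functions from the automorphic dual of $J$.

Let $\psi_t$ be the spherical function on that line with eigenvalue $t(2-t)$. By the Jacquet–Langlands correspondence and the bound $7/64$ towards the Ramanujan conjecture [8], each function in the average is either constant or bounded in absolute value by $\psi_{25/32}$. Here $25/32=1-2\cdot7/64$.

The constant function has weight zero, since $\varphi_s(r)\to0$. Thus
$$\varphi_s(r)\le\psi_{25/32}(r)=O(e^{-25r/32}),$$
which contradicts $s<25/32$. $\square$

## 6. Free quotients

**6.1** Let $X$ be a compact Kähler manifold of dimension $n$, with Kähler form $\omega$. For a divisor $D$, put $\mathrm{vol}(D)=\int_D\omega^{n-1}/(n-1)!$. The next lemma is a form of the inequalities in [32] and [10].

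**Lemma 6.1.** *If $u$ is a non-constant meromorphic function on $X$ with polar divisor $D$, then*
$$\lambda_1(X)\,\mathrm{vol}(X)\le8\pi\,\mathrm{vol}(D).$$

*Proof.* Away from an analytic set of complex codimension at least two, $u$ is a holomorphic map to the unit sphere $S^2$. The image of the volume measure has no atoms. By Hersch's lemma [20], after composing with a Möbius transformation we may assume that the three coordinate functions $u_j$ have mean zero.

Holomorphicity gives
$$\sum_j|du_j|^2\,\frac{\omega^n}{n!}=2\,u^*\omega_{S^2}\wedge\frac{\omega^{n-1}}{(n-1)!}.$$
The fibres of $u$ are linearly equivalent to $D$, so the right side has integral $8\pi\,\mathrm{vol}(D)$.

The $u_j$ are bounded and have finite energy, and the omitted set has zero capacity. So they lie in $W^{1,2}(X)$. Add the three inequalities $\lambda_1\int u_j^2\le\int|du_j|^2$ and use $\sum u_j^2=1$. $\square$

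**Theorem 6.2.** *Let $X$ be a closed complex hyperbolic manifold, and let $q:X'\to X$ be a connected cover of degree $m$. Let $f:X'\to C$ be a non-constant holomorphic orbifold map to a closed hyperbolic 2-orbifold. Suppose that the Riemann surface underlying $C$ has a meromorphic function of degree $e\geq 1$. Then*
$$\lambda_1(X)\le\frac{16\,m\,e}{|\chi^{\mathrm{orb}}(C)|}.$$

*Proof.* Give $C$ curvature $-4$, so that its area is $\pi|\chi^{\mathrm{orb}}(C)|/2$. The map $f$ lifts to a holomorphic map from the ball to the disc. By the Schwarz lemma, $f^*\omega_C\le\omega$.

The form $f^*\omega_C$ has complex rank at most one, so its trace with respect to $\omega$ is at most $1$. Integrating, we find that a general fibre $\Phi$ satisfies
$$\frac\pi2\,|\chi^{\mathrm{orb}}(C)|\,\mathrm{vol}(\Phi)\le\mathrm{vol}(X')=m\,\mathrm{vol}(X).\tag{1}$$

Let $u$ be the pullback to $X'$ of the given meromorphic function. Its polar divisor $D'$ has volume $e\,\mathrm{vol}(\Phi)$. For $t\in\mathbb C$, let $N_t$ be the meromorphic function on $X$ obtained by multiplying the values of $u-t$ over the fibres of $q$.

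Some $N_t$ is non-constant, for otherwise $u$ would satisfy a polynomial with constant coefficients. Its polar divisor is at most $q_*D'$. Lemma 6.1 now gives
$$\lambda_1(X)\,\mathrm{vol}(X)\le8\pi e\,\mathrm{vol}(\Phi).$$
Combine this with (1). $\square$

**Corollary 6.3.** *In Theorem 6.2, $\lambda_1(X)\le16m$ if $C$ has genus at least two, and $\lambda_1(X)\le64m$ if $C$ has genus one.*

*Proof.* In genus $g\ge2$, a ratio of independent holomorphic 1-forms has degree at most $2g-2\le|\chi^{\mathrm{orb}}(C)|$. In genus one, take $e=2$. There is then at least one cone point, so $|\chi^{\mathrm{orb}}(C)|\ge1/2$. $\square$

**6.2** We use three known results about a compact Kähler manifold $X$.

(a) (Catanese [13]) If two independent classes in $H^1(X,\mathbb C)$ have zero cup product, then $X$ maps holomorphically onto a curve of genus at least two.

(b) (Delzant [17]) If a non-zero class in $H^1(X,\mathbb R)$ lies outside the Bieri–Neumann–Strebel invariant of $\pi_1(X)$, then $X$ maps holomorphically onto a closed hyperbolic 2-orbifold of genus at least one.

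(c) (Carlson–Toledo [12, §7]) Let $f$ be a harmonic map from $X$ to a closed real or complex hyperbolic manifold. Then its image lies in a closed geodesic or a point, or it factors through a holomorphic map to a compact Riemann surface, or the target is complex hyperbolic and $f$ is holomorphic or antiholomorphic.

*Proof of Theorem 1.4.* Choose a torsion-free congruence subgroup $\Gamma_1<\Gamma$. Let $X$ and $X'$ be the quotients of $\mathbb H^n_{\mathbb C}$ by $\Gamma_1$ and $\Gamma_1\cap\Delta$. The degree $m$ of $X'\to X$ is at most $[\Gamma:\Delta]$.

Two independent classes on $\Delta$ with zero cup product restrict to two such classes on $X'$. By (a), Corollary 6.3 and Proposition 5.1,
$$\Lambda_n\le\lambda_1(X)\le16m,$$
contrary to hypothesis.

A surjection onto a non-abelian free group would give two such classes. Since $\Lambda_n>16$ for $n\ge11$, the last assertion follows by applying the first to each congruence subgroup, with index one. $\square$

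*Proof of Theorem 1.5.* For $n\ge42$ we have $\Lambda_n>64$. Take $\Gamma_1$ as above. By (b), Corollary 6.3 and Proposition 5.1, every non-zero real character of $\Gamma_1$ lies in its Bieri–Neumann–Strebel invariant.

Membership of this invariant can be tested on a finite index subgroup, so the same holds for $\Gamma$. By [7, Theorem B1], this is equivalent to finite generation of $[\Gamma,\Gamma]$.

If $[\Gamma,\Gamma]$ has $r$ generators and $\Gamma$ has $s$, then every intermediate subgroup has at most $r+s$ generators. This gives the bound on homology. $\square$

*Proof of Theorem 1.6.* Put $X=\Gamma\backslash\mathbb H^n_{\mathbb C}$ and represent the homomorphism by a harmonic map $f:X\to Y$. In both cases $\Lambda_n>16$, so $X$ does not map holomorphically onto a curve of genus at least two.

Abelian subgroups of $\pi_1(Y)$ are cyclic. By (c), it therefore remains to exclude a non-constant holomorphic $f$ in case (ii), after conjugating the complex structure of $Y$ if necessary.

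Put $a=(d^2+d+4)/2$. By [3], the ample bundle $K_Y^{\otimes a}$ has no base points, and so defines a finite map. A suitable ratio of its sections therefore pulls back to a non-constant meromorphic function on $X$. The polar divisor $D$ of this function is contained in a divisor of $f^*K_Y^{\otimes a}$.

We have $c_1(K_Y)=(d+1)[\omega_Y]/\pi$. By the Schwarz lemma for balls, $f^*\omega_Y\le\omega$, so its trace is at most $d$. Hence
$$\mathrm{vol}(D)\le\frac{a\,d(d+1)}{\pi}\,\mathrm{vol}(X).$$
Lemma 6.1 gives $\lambda_1(X)\le4d(d+1)(d^2+d+4)$, contradicting Proposition 5.1. $\square$
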